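# SLE₄ and the scaling limit of free field level lines on non-periodic graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schramm and Sheffield proved that the zero level line of the discrete Gaussian free field on a doubly periodic triangulation converges to SLE₄. We remove the periodicity. On any uniformly elliptic sequence of planar triangulations whose Green functions converge to the continuum one, the level line with boundary values $\pm\sqrt{\pi/8}$ converges to chordal SLE₄ in the uniform metric. This covers almost every realization of stationary, ergodic, uniformly elliptic conductances on $\mathbb Z^2$. On the same graphs, the level line of the massive field converges to massive SLE₄.

## 1 Introduction

SLE₄ plays the role of a level line for the planar Gaussian free field [7, 17]. This picture comes from a theorem of Schramm and Sheffield [16] on the discrete Gaussian free field (DGFF): on a doubly periodic triangulation, with boundary values $\pm\lambda$ on two complementary arcs, the interface between positive and negative vertices converges to SLE₄. The core of their proof is the height gap lemma: seen from a distance, the field equals $\lambda$ on one side of the interface and $-\lambda$ on the other. They obtain it by constructing the limiting law of the field around a typical point of the interface, a construction that uses periodicity.

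The theorem was extended to Ginzburg–Landau fields by Miller [12], and a recent preprint treats uniform Lipschitz surfaces [13]. Both concern periodic lattices. Aru, Lupu and Sepúlveda [2] gave a short convergence proof for interfaces of the metric graph field, but those are different curves. For random conductances the field is known to converge (see [1]), and Biskup asked for the scaling limit of its level sets [4, Problem 1.23 in the arXiv version]. Convergence of the field does not answer this, because the interface depends on signs at the scale of the mesh. To our knowledge, convergence of the level line was not known for random conductances or for any other general non-periodic class of graphs.

Our identification of the limit resembles the method used by Papon [14] for the massive harmonic explorer, following a proposal of Makarov and Smirnov [11]. There, no absolute continuity with respect to a known model is available. One takes a subsequential limit whose martingale observable is the SLE₄ observable plus a correction, and reads the law of the curve off the martingale property and Hadamard's formula. In [14] the correction is an explicit mass term. Here it is an unknown error in the height gap, and we prove that it vanishes.

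### 1.1 Main results

We work on triangulations $\mathbb T_\delta$ of mesh $\delta$ with conductances on their edges. The two assumptions, stated in Section 2.1, are uniform ellipticity (A1) and convergence of the Green functions (A2). No stationarity, symmetry or rate of convergence is required. Throughout, $\lambda=\sqrt{\pi/8}$.

**Theorem 1.1.** *Assume (A1) and (A2). Let $(\Omega_\delta,a_\delta,b_\delta)$ approximate a Jordan domain $\Omega$ with two marked boundary points $a,b$. Then the zero level line of the DGFF in $\Omega_\delta$ with boundary values $\pm\lambda$ converges in law to chordal SLE₄ in $\Omega$ from $a$ to $b$.*

A precise version is Theorem 5.12. Here are two families of examples.

- **Random conductances.** Take stationary ergodic conductances, bounded away from $0$ and $\infty$, on the triangular lattice or on $\mathbb Z^2$. In the second case, add to each face a diagonal of conductance zero. Let $\mathsf A$ be the homogenized matrix. Apply a linear map that makes $\mathsf A$ scalar, and divide the conductances by $\sqrt{\det\mathsf A}$. Then (A2) holds almost surely, by homogenization [1, 8] and Hölder regularity. So the level line converges for almost every environment. In the original units the boundary values are $\pm(\det \mathsf A)^{-1/4}\lambda$.
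- **Unstructured meshes.** Take any uniformly acute triangulations with edge lengths of order $\delta$ and cotangent weights. The discrete energy is the Dirichlet energy of the piecewise affine interpolation, so (A2) follows from convergence of the Galerkin method and Hölder regularity.

Let $m\ge0$ be bounded and continuous on $\mathbb C$, and let $A_x$ be one third of the area of the triangles at $x$. The massive DGFF is the DGFF weighted by $\exp(-\frac12\sum_x m(x)^2A_x\varphi(x)^2)$.

**Theorem 1.2.** *Under the same assumptions, the zero level line of the massive DGFF converges in law to massive SLE₄ with mass $m$, as defined in [14].*

We do not treat other boundary values or degenerate conductances.

### 1.2 Outline of the proof of Theorem 1.1

Sections 2 to 4 show that the driving functions are tight. In any limit, the conditional mean of the field has boundary values $\mu_t$ that are bounded, positive on the left of the tip and negative on its right. We consider at once all limits obtained by conditioning on the past and zooming in at the tip. They form a compact set of laws.

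Section 5 has three steps. First, the martingale property forces SLE₄ as soon as $|\mu_t|\le\lambda$. Second, if the supremum $\alpha$ of $\mu$ exceeded $\lambda$, zooming would produce a limit in which $\mu$ equals $\alpha$ on the whole left side and a constant $-\alpha'$ on the whole right side. Third, the symmetry $\varphi\mapsto-\varphi$, applied inside a small disc, shows that $\alpha=\alpha'=\lambda$ in any such limit. The law of the field around a point of the interface is never constructed.

Several tools are borrowed. The expectation bounds in Lemma 2.2 adapt those of [16, Section 3]. Expanding an observable at infinity goes back to [9]. The flux martingale in Claim 5.5 is a continuum analogue of the excursion martingales of [15] and [14, Section 3]. That bounds on the conditional mean constrain a local set is a theme of [3]. We also use the isomorphism theorem of [10, 2] and the convergence criterion of [18].

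## 2 Setup

### 2.1 Assumptions on the graphs and on the domain

Each $\mathbb T_\delta$ is a triangulation of the plane with straight edges and conductances $c_{xy}\ge0$. For a finite set of vertices $V$, let $G_V$ be the inverse of $f\mapsto\sum_yc_{xy}(f(x)-f(y))$ with zero values off $V$. Continuum Green functions are inverses of $-\Delta$.

**(A1)** For some constant $K$, edge lengths lie in $[\delta/K,K\delta]$, angles are at least $1/K$, and $c_{xy}\in\{0\}\cup[1/K,K]$. The endpoints of any edge are joined by a path of at most $K$ edges of positive conductance.

**(A2)** For every disc $U$, $G_{U\cap\mathbb T_\delta}\to G_U$ as $\delta\to0$, locally uniformly off the diagonal.

The domain $\Omega_\delta$ is bounded by a simple cycle of $\mathbb T_\delta$, and $a_\delta,b_\delta$ are midpoints of two edges of this cycle. We assume that the cycle converges uniformly to $\partial\Omega$ as a parametrized curve, and that $a_\delta\to a$, $b_\delta\to b$. By Radó's theorem there are conformal maps $\psi_\delta:(\Omega_\delta,a_\delta,b_\delta)\to(\mathbb H,0,\infty)$ whose inverses converge uniformly.

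Constants $c,C$ may change from line to line and do not depend on $\delta$.

### 2.2 Definition of the discrete model

The DGFF $\varphi$ has density proportional to $\exp(-\frac12\sum_{\{x,y\}}c_{xy}(\varphi(x)-\varphi(y))^2)$. It equals $\lambda$ on the clockwise arc $\partial^+$ from $a_\delta$ to $b_\delta$, and $-\lambda$ on the other arc $\partial^-$.

Join the midpoints of the two sign-changing edges in every triangle that has them. This produces disjoint *interface loops* and one simple path $\gamma$ from $a_\delta$ to $b_\delta$, the *level line*. By planarity:

$$\gamma\text{ crosses the edge }xy\iff\begin{array}{l}\text{one endpoint is joined to }\partial^+\text{ by a positive path,}\\ \text{and the other to }\partial^-\text{ by a negative path.}\end{array}\tag{2.1}$$

Let $S_k=S_k^+\cup S_k^-$ consist of the boundary vertices and the endpoints of the first $k$ edges crossed by $\gamma$, split according to sign. Let $\mathcal F_k$ be generated by $S_k$ and $\varphi|_{S_k}$. Write $G_k$ for the Green function of the random walk killed on $S_k$, and $\omega_k(w,\cdot)$ for its hitting distribution from $w$. The martingale observable is

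$$M_k(w)=\mathbb E[\varphi(w)\mid\mathcal F_k]=\sum_x\omega_k(w,x)\varphi(x).$$

Each step reveals at most one vertex, which is chosen in an $\mathcal F_k$-measurable way. Hence, given $\mathcal F_k$, the increment $M_{k+1}-M_k$ is centered Gaussian with covariance $G_k-G_{k+1}$.

### 2.3 Random walk estimates

**Lemma 2.1.**

1. *Harmonic functions satisfy Harnack and Hölder estimates, and $G_V(x,y)\le C\log\big(2+\operatorname{diam}V/(|x-y|+\delta)\big)$.*
2. *Suppose the walk is killed before it can cross a curve that meets $B(x,r)$ and leaves $B(x,R)$. Then, started at $x$, it exits $B(x,R)$ alive with probability at most $C((r+\delta)/R)^\beta$, for some $\beta>0$.*
3. *There is $r(\delta)\to0$, with $r(\delta)\ge\sqrt\delta$, such that the following holds uniformly. Let $D$ be $\Omega_\delta$ minus an initial piece of $\gamma$. Let $\psi:D\to\mathbb H$ be conformal, with $\operatorname{dist}(\psi^{-1}(i),\partial D)\ge r(\delta)$. In the coordinate $\psi$, limits of bounded discrete harmonic functions are harmonic, the Green function converges to $G_{\mathbb H}$ off the diagonal, and the killed walk converges, up to time change, to Brownian motion stopped on $\mathbb R$.*

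*Proof.* These facts are standard (compare [9, Section 5] and [5, Section 3]), so we only recall the arguments. By (A1) the network is roughly isometric to $\mathbb Z^2$, so Delmotte's Gaussian bounds and Harnack inequality [6] apply. This gives (1). It also shows that at every scale the walk surrounds an annulus with probability bounded below, which gives (2).

A bounded positive harmonic function on a disc $U$ is, on a smaller disc, the $G_U$-potential of a positive measure of bounded mass. By (A2), its limits are harmonic. With (2), exit distributions from discs converge, and chaining them gives convergence of the walk away from $\partial D$. The last part of the trajectory is short by (2), so it is short in the coordinate $\psi$ by Beurling's estimate. Since $G_D-G_U$ is harmonic in $U\subset D$, the Green functions converge too. By Carathéodory compactness, all this is uniform when $\operatorname{dist}(\psi^{-1}(i),\partial D)$ is bounded below. It remains to let $r(\delta)\to0$ slowly. ∎

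By (1), (2) and the symmetry of $G_k$, for small $\delta$,

$$\max_x\omega_k(w,x)\le\delta^{\beta/3}\quad\text{if }\operatorname{dist}(w,S_k)\ge\sqrt\delta.\tag{2.2}$$

### 2.4 Heights along the level line

**Lemma 2.2.** *There are constants $0<c_0\le\lambda\le C_0$ with the following property. Consider a DGFF with boundary values in $[-\lambda,\lambda]$, conditioned on its signs on a set $S=S^+\cup S^-$ of interior vertices. Suppose that each vertex of $S$ is adjacent to the boundary or to a vertex of $S$ of opposite sign. Then for all weights $p:S\to[0,\eta]$ and all $u>0$,*

$$\mathbb P\Big(\sum p|\varphi|\notin\Big[c_0\sum p-u,\ C_0\sum p+u\Big]\Big)\le2e^{-u/\eta}.$$

*Proof.* Tilt the conditioned law by $\exp(\sum_{x\in S}\theta_x|\varphi(x)|)$, where $|\theta_x|\le1$. We claim that $c_0\le\mathbb E_\theta|\varphi(x)|\le C_0$ on $S$.

Let $\bar m$ be the maximum of $\lambda$ and of these expectations. Given $\varphi|_S$, the rest of the field is a DGFF, with bounded variance at bounded graph distance from $S$. So $\mathbb E_\theta|\varphi(y)|\le\bar m+C$ at such vertices $y$.

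Given all other values, $\varphi(y)$ is a Gaussian of variance of order one, possibly conditioned on its sign. Its center is within $O(1)$ of the weighted average of its neighbors. Hence $v(y)=\mathbb E_\theta[\varphi(y)^+]$ is at most its own weighted average plus $C$.

Iterate this $K$ times from $x\in S^+$, stopping on $S^-$ and on the boundary, where $v\le\lambda$. By (A1), the walk is stopped with probability at least some $p_0>0$. Therefore

$$v(x)\le p_0\lambda+(1-p_0)(\bar m+C)+KC.$$

The same holds on $S^-$, so $\bar m\le C_0$. The center of the conditional Gaussian at $x$ is then $O(1)$ with probability at least $1/2$, which gives the lower bound $c_0$.

By the claim, the derivative of $s\mapsto\log\mathbb E\exp(s\sum p|\varphi|)$ lies between $c_0\sum p$ and $C_0\sum p$ for $|s|\le1/\eta$. Apply Markov's inequality with $s=\pm1/\eta$. ∎

Prescribing the first $k$ steps of $\gamma$ is a conditioning of this type. For $j\le k$, call the vertices of $S_j$ *old* and those of $S_k\setminus S_j$ *new*. Then

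$$M_k-M_j=\sum_{\rm new}\omega_k\varphi-\sum_{\rm old}(\omega_j-\omega_k)\varphi,$$

and both families of weights are nonnegative, with the same total mass.

Apply Lemma 2.2 with $\eta=\delta^{\beta/3}$ and $u=\delta^{\beta/6}$, and take a union bound. With probability at least $1-\delta^{10}$, the following hold for all $j\le k$ and all $w$ at distance at least $\sqrt\delta$ from $S_k$, up to errors $O(\delta^{\beta/6})$:

$$c_0\omega_k(S_k^+)-C_0\omega_k(S_k^-)\le M_k\le C_0\omega_k(S_k^+)-c_0\omega_k(S_k^-),\tag{2.3}$$

$$|M_k-M_j|\le2C_0\,\omega_k(\text{new}),\tag{2.4}$$

$$M_k-M_j\ge c_0\,\omega_k(\text{new}^+)-C_0\big(\omega_k(\text{new}^-)+(\omega_j-\omega_k)(\text{old}^+)\big).\tag{2.5}$$

The mirror image of (2.5) holds as well.

## 3 Tightness

### 3.1 Loewner chains

For a continuous function $W$, let $g_{s,t}$ solve $\partial_tg=2/(g-W_t)$ with $g_{s,s}(z)=z$, and put $g_t=g_{0,t}$. A point is *swallowed* when its trajectory meets $W$. For $x<W_s$ write $x_t=g_{s,t}(x)$ and $X_t=W_t-x_t$. Until $x$ is swallowed,

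$$g_{s,t}'(x)=\exp\Big(-\int_s^t\frac{2\,du}{X_u^2}\Big)\le1.$$

So the flow contracts distances on each side of $W$.

Let $L_{s,t}$ be the supremum of $g_{s,t}(x)$ over the points $x<W_s$ not swallowed by time $t$. Define $R_{s,t}$ symmetrically, and put $L_t=L_{0,t}$, $R_t=R_{0,t}$. The interval $(L_{s,t},R_{s,t})$ is the image of the boundary created during $(s,t]$. Comparison with a constant driving function gives

$$\min_{[s,t]}W-2\sqrt{t-s}\le L_{s,t}\le\min_{[s,t]}W,\tag{3.1}$$

and similarly for $R_{s,t}$. As a function of $(t,W)$, $L_t$ is lower semicontinuous and $R_t$ is upper semicontinuous.

With $P_t(z)=\frac1\pi\operatorname{Im}\frac{-1}{g_t(z)-W_t}$, Hadamard's formula for the Green function of the slit domain reads $\partial_tG_t(z,w)=-2\pi P_t(z)P_t(w)$.

### 3.2 Zooms and tightness of the driving function

A *zoom* is a sequence $(\delta_n,\tau_n,Z_n,y_n)$ of the following kind. The mesh $\delta_n$ tends to $0$, $\tau_n$ is a stopping time, and $y_n>0$. The variable $Z_n$ is an $\mathcal F_{\tau_n}$-measurable probability density with $\delta_n\|Z_n\|_\infty\to0$.

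Set $\mathbb Q_n=Z_n\mathbb P$. Let $\psi_n$ map $\Omega_{\delta_n}\setminus\gamma[0,\tau_n]$ onto $\mathbb H$ as follows: apply $\psi_{\delta_n}$ and the Loewner map of the initial piece, translate the tip to $0$, and divide by $y_n$. We require that the distance from $\psi_n^{-1}(i)$ to the boundary, divided by $r(\delta_n)$, tends to infinity in $\mathbb Q_n$-probability.

The choice $\tau_n=0$, $Z_n=y_n=1$ is the *trivial zoom*. For any zoom, (2.3)–(2.5) hold with $\mathbb Q_n$-probability tending to one, and the conditional law of the field given $\mathcal F_{\tau_n}$ is unchanged.

We identify points with their images under $\psi_n$. Let $W^n$ be the driving function of the rest of $\gamma$. By Beurling's estimate one step has a vanishing effect on bounded regions, so we do not distinguish a time from the step at which it is reached.

**Proposition 3.1.** *For every zoom, $(W^n)$ is tight. Moreover, for $\rho\ge C\sqrt h$,*

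$$\limsup_n\mathbb Q_n\big(\operatorname{osc}_{[0,h]}W^n\ge\rho\big)\le2e^{-c\rho^2/h}.\tag{3.2}$$

*Proof.* Let $\varepsilon=\sqrt h/\rho$. Suppose that the oscillation first reaches $\rho$ at a time $\sigma\le h$. By symmetry, assume that $W^n_\sigma=W^n_s+\rho$, where $s<\sigma$ is a time of minimum on $[0,\sigma]$.

We have $g_t(i\rho)=i\rho+O(h/\rho)$ for $t\le\sigma$. By (3.1), $L_{s,\sigma}\ge W_s^n-2\sqrt h$ and $R_{s,\sigma}\le W^n_\sigma+2\sqrt h$. Now compare harmonic measures from $i\rho$ at times $s$ and $\sigma$, using Lemma 2.1(3). Up to $o(1)$:

- the positive vertices gain mass at least $c-C\varepsilon$;
- the new negative vertices have mass at most $C\varepsilon$;
- the old positive vertices lose mass at most $C\varepsilon$.

For small $\varepsilon$, (2.5) shows that $M(i\rho)$ increases by at least a constant $c$.

On the other hand, $M(i\rho)$ has conditionally Gaussian increments. By Hadamard's formula their total variance up to time $\sigma\wedge h$ is at most $Ch/\rho^2+o(1)$. The exponential martingale inequality gives (3.2).

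In particular $\sup_{[0,s]}|W^n|$ is tight for every $s$. By Koebe's theorem, restarting at time $s$ therefore gives another zoom. So (3.2) holds on every interval $[s,s+h]$, and a union bound gives tightness. ∎

## 4 Scaling limit of the martingale observable

Let $H^n_t$ be the observable at time $t$, transported to $\mathbb H$ by $g_t\circ\psi_n$. We use locally uniform convergence on $[0,\infty)\times\mathbb H$. Identities between boundary values are meant almost everywhere.

**Proposition 4.1.** *For every zoom, $(W^n,H^n)$ has subsequential limits in law. Any limit $(W,H)$ is continuous and has the following properties.*

- **(S1)** *$H_t$ is the bounded harmonic extension of a function $\mu_t$, with $c_0\le\mu_t\le C_0$ on $(-\infty,W_t)$ and $-C_0\le\mu_t\le-c_0$ on $(W_t,\infty)$.*
- **(S2)** *$\mu_t(g_{s,t}(x))=\mu_s(x)$ for the points $x$ not swallowed during $[s,t]$.*
- **(S3)** *Until $z$ is swallowed, $M_t(z)=H_t(g_t(z))$ is a martingale, and $d\langle M(z),M(w)\rangle_t=2\pi P_t(z)P_t(w)\,dt$.*
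- **(S4)** *$\mathbb E[(\operatorname{osc}_{[0,h]}W)^4]\le Ch^2$.*

*Proof.* By (2.3) and Lemma 2.1, $H^n_t$ is bounded and equicontinuous in space on compact sets, with probability tending to one. Its limits are harmonic. They satisfy (2.3) with the harmonic measures of the two half-lines, and letting $z$ tend to the boundary gives (S1).

By (2.4), $|H^n_t(g_{s,t}(z))-H^n_s(z)|$ is at most $2C_0$ times the harmonic measure of $[L_{s,t},R_{s,t}]$ from $g_{s,t}(z)$, plus $o(1)$. With (3.1) and Proposition 3.1, this gives equicontinuity in time. The inequality passes to the limit by semicontinuity of $L$ and $R$. Letting $z$ tend to an unswallowed boundary point gives (S2).

For (S3), stop at time $1/\varepsilon$ or when $\operatorname{Im}g_t(z)$ or $\operatorname{Im}g_t(w)$ reaches $\varepsilon$. The stopped discrete martingales have conditionally Gaussian increments of bounded total variance, so their increments have bounded moments. Their covariation $G_0-G_k$ converges to $2\pi\int P_t(z)P_t(w)\,dt$. Hence the martingale property and the bracket pass to the limit. Finally, (S4) follows from (3.2). ∎

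Let $\mathcal S$ be the set of all laws of $(W,H)$ obtained as limits along zooms. We use the right-continuous filtration $(\mathcal F_t)$ of $(W,H)$. There are two natural operations:

- *scaling*, which gives $(y^{-1}W_{y^2t},\,H_{y^2t}(y\,\cdot))$;
- *restarting* at a stopping time $\tau$, which gives the conditional law of $(W_{\tau+t}-W_\tau,\,H_{\tau+t}(W_\tau+\cdot))$ given $\mathcal F_\tau$.

A set of laws is *stable* if it is compact, invariant under scaling, and almost surely invariant under restarting.

**Proposition 4.2.** *The set $\mathcal S$ is stable.*

*Proof.* Given a sequence in $\mathcal S$, choose a sufficiently late term from each corresponding zoom. These terms form a zoom, so Proposition 4.1 gives compactness. Scaling amounts to changing $y_n$.

Fix $s$, and let $F\ge0$ be a bounded continuous function of the process up to time $s$, with positive mean. Restart the zoom at time $s$ and multiply $Z_n$ by $F$, normalized. This is again a zoom. So the law after time $s$, weighted by $F$, belongs to $\mathcal S$.

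Since $\mathcal S$ is closed, we may replace $F$ by the indicator of an event of positive probability. Martingale convergence along finite partitions then shows that the conditional law given the process up to time $s$ is almost surely in $\mathcal S$. For a stopping time, approximate it from above by dyadic times and use continuity. ∎

Any subset of $\mathcal S$ defined by requiring, at all times, a constant bound or a constant value for $\mu_t$ on one side of $W_t$ is also stable.

## 5 Characterization of the limiting curve

### 5.1 Martingale characterization of SLE₄

**Lemma 5.1.** *Consider a law in $\mathcal S$ with $\mu_0=\alpha$ on $(-\infty,0)$ and $\mu_0=-\alpha'$ on $(0,\infty)$. Put*

$$\nu_t=\mu_t-\alpha\mathbf 1_{(-\infty,W_t)}+\alpha'\mathbf 1_{(W_t,\infty)}.$$

*Then*

$$N_t=(\alpha+\alpha')W_t+\int\nu_t(x)\,dx,\qquad N_t'=\frac{\alpha+\alpha'}2(W_t^2-4t)+\int x\,\nu_t(x)\,dx$$

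*are local martingales, and $\langle N\rangle_t=2\pi t$. In particular, if $\nu\equiv0$, then $W/2$ is a standard Brownian motion and $\alpha+\alpha'=2\lambda$.*

*Proof.* By (S2), $\nu_t$ is supported in $[L_t,R_t]$. Using $g_t(z)=z+2t/z+O(z^{-2})$, we get

$$M_t(z)+\alpha'=\frac1\pi\operatorname{Im}\Big[(\alpha+\alpha')\log(g_t(z)-W_t)+\int\frac{\nu_t(x)\,dx}{x-g_t(z)}\Big]=\frac1\pi\operatorname{Im}\Big[(\alpha+\alpha')\log z-\frac{N_t}z-\frac{N_t'}{z^2}+\cdots\Big].$$

After localization, $N_t$ and $N'_t$ are Fourier coefficients of $M_t$ on a large semicircle, up to constants. Since $P_t(z)=\frac1\pi\operatorname{Im}(-1/z+\cdots)$, the first assertions follow from (S3).

If $\nu\equiv0$, Lévy's theorem identifies $W$. Then $4(\alpha+\alpha')^2=2\pi$. ∎

**Proposition 5.2.** *Consider a law in $\mathcal S$ with $\mu_0=\lambda$ on $(-\infty,0)$, $\mu_0=-\lambda$ on $(0,\infty)$, and $|\mu_t|\le\lambda$ for all $t$. Then $\nu\equiv0$.*

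*Proof.* Since $2\pi=16\lambda^2$, Lemma 5.1 shows that

$$Y_t=N_t^2-2\pi t-4\lambda N_t'=\Big(\int\nu_t\Big)^2+4\lambda\int(W_t-x)\nu_t(x)\,dx$$

is a local martingale with $Y_0=0$.

We have $-\lambda\le\nu_t\le0$ on the left of $W_t$ and $0\le\nu_t\le\lambda$ on its right. Let $d_-$ and $d_+$ be the integrals of $|\nu_t|$ on the two sides. A density bounded by $\lambda$ with mass $d$ on a half-line has first moment at least $d^2/(2\lambda)$. Hence

$$Y_t\le(d_+-d_-)^2-2(d_+^2+d_-^2)\le-(d_+^2+d_-^2).$$

A nonpositive local martingale started at $0$ vanishes, so $d_+=d_-=0$. ∎

### 5.2 Zooming in on the largest boundary value

**Proposition 5.3.** *Let $\mathcal K\subset\mathcal S$ be stable. Suppose that $\mu_t\le\alpha$ for all $t$, under every law in $\mathcal K$. Then one of the following holds.*

1. *Under some law in $\mathcal K$, $\mu_t=\alpha$ on $(-\infty,W_t)$ for all $t$.*
2. *There is $\theta>0$ such that, under every law in $\mathcal K$ and for every $T$, almost surely $\mu_T\le\alpha-\theta$ on $(L_T,W_T)$.*

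*The mirror statement holds on the right of $W_t$.*

Assume that (1) fails, and write $k_t=\alpha-\mu_t\ge0$. We deduce (2) from four claims, each valid under every law in $\mathcal K$.

**Claim 5.4.** *Almost surely, there are no $s\ge0$ and $\eta>0$ such that $k_t=0$ on $(W_t-\eta,W_t)$ for all $t\in[s,s+\eta]$.*

**Claim 5.5.** *Let $x<\ell<0$, and suppose that $k_0=0$ on $(x-\eta,\ell)$ for some $\eta>0$. Then almost surely $\ell$ is not swallowed strictly before $x$.*

**Claim 5.6.** *Almost surely, there is no $T$ such that $k_T$ vanishes on a subinterval of $(L_T,W_T)$.*

**Claim 5.7.** *There is $\theta_0>0$, depending only on $\mathcal K$, with the following property. Let $r>0$ and $x\in[-r,0)$. Let $\rho$ be the first time at which $x$ is unswallowed, $X_\rho=4r$, and $\int_{x_\rho}^{x_\rho+2r}k_\rho\le\theta_0r$. Then*

$$\mathbb E[g_\rho'(x);\rho<\infty]\le1/64.$$

*Proof of Proposition 5.3 given Claim 5.7.* Let $\theta=\theta_0/10$. Fix $T$ and $r_0>0$, and set

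$$E=\Big\{y\in(L_T,W_T-r_0):\int_y^{y+r}k_T\le\theta r\text{ for all }r\le r_0\Big\}.$$

By Lebesgue's differentiation theorem, it suffices to show that $|E|=0$ almost surely.

Cut $[0,T]$ into $n$ equal intervals. Let $[u',u]$ be one of them, and put $\Lambda=W_u-L_{u',u}$. Suppose that $x\in(W_u-\Lambda,W_u)$ is unswallowed at time $T$ and that $x_T\in E$.

For $r\in(\Lambda,r_0]$, let $t$ be the last time in $[u,T]$ with $X_t=r$. It exists because $X_u<r<X_T$, and it increases with $r$.

Take $x'\in[x_t,x_t+r/2]$, and let $X'$ be the distance from its trajectory to $W$. Let $l=X-X'$. After time $t$ we have $X\ge r$, $l\le r/2$ and $X'\ge r/2$. Moreover $-\dot l=2l/(XX')$. Therefore

$$\log\frac{g'_{t,T}(x_t)}{g'_{t,T}(x')}=\int_t^T\Big(\frac2{X'^2}-\frac2{X^2}\Big)ds=\int_t^T\Big(\frac1X+\frac1{X'}\Big)(-\dot l)\,ds\in\Big[0,\frac32\Big].$$

By (S2) and the definition of $E$, it follows that

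$$\int_{x_t}^{x_t+r/2}k_t\le e^{3/2}\theta r/2\le\theta_0r/4.$$

Apply this with $r=4^j\Lambda$ for $1\le j\le J$, where $J=\max(0,\lfloor\log_4(r_0/\Lambda)\rfloor)$. The stopping times of Claim 5.7 at these $J$ successive scales all occur by time $T$. Since $g'$ decreases in time, restarting at each of them gives

$$\mathbb E\big[g'_{u,T}(x)\mathbf 1_{x_T\in E}\mid\mathcal F_u\big]\le64^{-J}\le64(\Lambda/r_0)^3.$$

Integrate over $x$ and use (3.1) and (S4):

$$\mathbb E\,|E\cap(L_{u',T},L_{u,T})|\le64r_0^{-3}\,\mathbb E\Lambda^4\le Cr_0^{-3}(T/n)^2.$$

Summing over the $n$ intervals and letting $n\to\infty$ gives $\mathbb E|E|=0$. ∎

*Proof of Claim 5.4.* We may take $s$ rational. The event that a suitable $\eta$ exists belongs to $\mathcal F_s$, by right-continuity. If it had positive probability, restarting at $s$ would give a law in $\mathcal K$ under which it holds almost surely at time $0$. Scale this law by $y\to0$. Any subsequential limit lies in $\mathcal K$ and satisfies (1), a contradiction. ∎

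*Proof of Claim 5.5.* Let $\zeta$ be the swallowing time of $\ell$, and let $v\in[x,\ell)$. Before $\zeta$, the function $\alpha-M_t$ vanishes on the boundary near $v$, by (S2). Its normal derivative at $v$ is

$$\frac{g_t'(v)}\pi\int\frac{k_t(y)\,dy}{(y-g_t(v))^2}.$$

This is a nonnegative local martingale on $[0,\zeta)$. Indeed, after localization it is the bounded limit of $(\alpha-M_t(v+ih))/h$ as $h\to0$.

Multiply by $\pi$ and integrate over $v\in[x,\ell-\varepsilon]$. We obtain the nonnegative local martingale

$$I_t=\int k_t(y)\Big(\frac1{y-g_t(\ell-\varepsilon)}-\frac1{y-g_t(x)}\Big)dy.$$

Since $k_0\le\alpha-c_0$ on $(\ell,0)$, we have $I_0\le(\alpha-c_0)\log(1/\varepsilon)+O(1)$. Since $k_t\ge\alpha+c_0$ on $(W_t,\infty)$, we have

$$I_t\ge(\alpha+c_0)\log\frac{W_t-g_t(x)}{W_t-g_t(\ell-\varepsilon)}.$$

Let $B$ be the event that $\ell$ is swallowed strictly before $x$. On $B$, as $t\uparrow\zeta$, the numerator has a positive limit. The denominator has limit at most $\varepsilon$, by contraction. The maximal inequality, with $\varepsilon\to0$, gives

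$$\mathbb P(B)\le q:=\frac{\alpha-c_0}{\alpha+c_0}<1.$$

Let $\zeta_n$ be the minimum of $n$ and the first time at which $W_t-g_t(\ell)\le1/n$. Restarting at $\zeta_n$ gives $\mathbb P(B\mid\mathcal F_{\zeta_n})\le q$. These conditional probabilities converge to $\mathbf 1_B$, so $\mathbb P(B)=0$. ∎

*Proof of Claim 5.6.* Suppose that $k_T=0$ on $(y,y+2\eta)\subset(L_T,W_T)$. By contraction and (3.1), $s\mapsto L_{s,T}$ is continuous, and it goes from $L_T$ to $W_T$. So $L_{s,T}\in(y+\eta,y+2\eta)$ for all $s$ in some open interval.

Take a rational $s$ in this interval. The preimage of $(y,L_{s,T})$ under $g_{s,T}$ is an interval $(x_0,e)$ of length at least $\eta$, on which $k_s=0$. Its points are unswallowed at time $T$, whereas all points of $[e,W_s)$ are swallowed.

Let $\ell\ge e$ be the right end of the maximal interval containing $(x_0,e)$ on which $k_s=0$. If $\ell<W_s$, then $\ell$ is swallowed strictly before any rational $x\in(x_0,e)$. Claim 5.5, applied after restarting at $s$, excludes this almost surely.

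Hence $k_s=0$ on $(W_s-\eta,W_s)$ for all rational $s$ in an open interval. By continuity this holds for all $s$ in that interval, contradicting Claim 5.4. ∎

*Proof of Claim 5.7.* By scaling, take $r=1$. First consider large times. We have $X_t\le1+\operatorname{osc}_{[0,t]}W+2\sqrt t$. By (S4), the variables

$$V_j=2^{-j}\big(1+\operatorname{osc}_{[0,2^j]}W+2^{1+j/2}\big)^2$$

have bounded means. If $x$ is unswallowed at time $2^n$, then

$$-\log g'_{2^n}(x)\ge\sum_{j=1}^n\frac1{V_j}\ge\frac{n^2}{\sum_{j=1}^nV_j}.$$

The right side tends to infinity in probability, uniformly on $\mathcal S$. So we can fix $T$ with $\mathbb E[g_\rho'(x);T<\rho<\infty]\le1/128$.

Let $B(\theta_0)$ be the event that, for some $t\le T$, the interval $[L_t,W_t]$ contains a unit interval on which $k_t$ has integral at most $\theta_0$. By contraction, $L_\rho\le x_\rho+1$, so $\{\rho\le T\}\subset B(\theta_0)$.

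The event $B(\theta_0)$ is closed, because $L_t$ is lower semicontinuous. As $\theta_0\downarrow0$ it decreases to $B(0)$, which is null by Claim 5.6. Its probability is upper semicontinuous in the law, and $\mathcal K$ is compact. By Dini's theorem, this probability is at most $1/128$ on all of $\mathcal K$ when $\theta_0$ is small. ∎

### 5.3 Symmetry of constant boundary values

**Proposition 5.8.** *Suppose that under some law in $\mathcal S$ we have, for all $t$, $\mu_t=\alpha$ on $(-\infty,W_t)$ and $\mu_t=-\alpha'$ on $(W_t,\infty)$. Then $\alpha=\alpha'=\lambda$.*

By Lemma 5.1, the limit is SLE₄ and $\alpha+\alpha'=2\lambda$. To prove $\alpha=\alpha'$, we construct two modifications of the field that are opposite in a disc and whose level lines coincide there.

Fix a zoom converging to the given law, and work in the coordinate $\psi_n$. Call a sequence of fields *admissible* if it agrees with $\varphi$ on $S_{\tau_n}$ and its law is contiguous to that of $\varphi$. Contiguity means that for each $\varepsilon>0$ there is $\varepsilon'>0$ such that events of asymptotic probability at most $\varepsilon'$ for $\varphi$ have asymptotic probability at most $\varepsilon$ for the new field. We use two consequences of the Cameron–Martin formula.

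**(a)** Adding a fixed $f\in C_c^\infty(\mathbb H)$ preserves admissibility. Indeed, its discrete energy is bounded, by (A1) and Koebe's theorem.

**(b)** Let $\Delta'\Subset\Delta\Subset\mathbb H$ be discs. In $\Delta$ write $\varphi=\xi+h$, where $\xi$ is a zero-boundary DGFF and $h$ is harmonic and independent of $\xi$. Let $\chi\in C_c^\infty(\Delta)$ equal $1$ on $\Delta'$. Since $h$ is harmonic, the energy of $\chi h$ equals

$$\sum c_{xy}h(x)h(y)(\chi(x)-\chi(y))^2.$$

This is tight, because $h$ has tight mean and bounded variance on the support of $\chi$. So replacing $\varphi$ in $\Delta$ by $\pm\xi+(1-\chi)h$ changes the law contiguously in both directions. We get two admissible fields, equal to $\xi$ and $-\xi$ on $\Delta'$.

We also use the following isomorphism theorem [2, Propositions 2.4 and 2.5], which extends [10]. Consider a DGFF on a finite network with boundary values $u\ge0$. It can be coupled with a Poisson process of boundary-to-boundary excursions so that it is positive at every interior vertex they visit. The intensity of the excursion $(x_0,\dots,x_k)$ is

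$$\tfrac12u(x_0)u(x_k)\prod_{j=1}^kc_{x_{j-1}x_j}\prod_{j=1}^{k-1}\Big(\sum_yc_{x_jy}\Big)^{-1}.$$

Put $o=20i$, $\Delta=B(o,9)$ and $\Delta'=B(o,8)$. Let $U$ be the $\frac14$-neighborhood of the arch

$$o+\big([1,5]\cup\{5e^{i\vartheta}:0\le\vartheta\le\pi\}\cup[-5,-1]\big).$$

**Claim 5.9.** *Let $\Gamma\subset\mathbb H$ be a polygonal path, and let $\eta>0$. For an admissible field, consider the event that the field exceeds $-\kappa$ along some lattice path within uniform distance $\eta$ of $\Gamma$. Its probability tends to one as $n\to\infty$ and then $\kappa\to\infty$. The same holds with signs reversed, and for $\xi$ when $\Gamma\subset\Delta$.*

**Claim 5.10.** *With probability bounded below, there is a circuit made of two paths $\pi_+$ and $\pi_-$, joined by two edges, such that:*

- *$\xi>0$ on $\pi_+$, and $\pi_+$ runs along the inner side of an interface loop $\ell$ of $\xi$ that surrounds $o$ in $\{1<|z-o|<2\}$;*
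- *$\xi<0$ on $\pi_-$, and $\pi_-$ runs in $U$ from the eastern part of $\ell$ to its western part.*

Such a circuit bounds a region $Q$ that contains the disc $\Delta''=B(o+\frac72i,1)$.

**Claim 5.11.** *There are $T<\infty$ and two admissible fields, opposite on $\Delta'$, for which the following holds with probability bounded below. Their level lines cross the same edges in $\Delta''$, they have crossed all of them by time $T$, and they meet $B(o+\frac72i,\frac34)$.*

*Proof of Proposition 5.8 given Claim 5.11.* Let $M^{(1)},M^{(2)}$ be the harmonic extensions of the two fields from their revealed sets at time $T$. Fix a finite $\varepsilon$-net of $B(o+\frac72i,\frac34)$.

SLE₄ almost surely avoids the net. By admissibility, at each point of the net and for $j=1,2$,

$$M^{(j)}=\alpha\,\omega^{(j)}(S^+)-\alpha'\omega^{(j)}(S^-)+o(1)\tag{5.1}$$

in probability. Here $\omega^{(j)}$ is the hitting distribution of the corresponding revealed set $S^+\cup S^-$.

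On the event of Claim 5.11, choose a point $w$ of the net within $\varepsilon$ of the level lines. The walk from $w$ is killed before leaving $\Delta''$, except with probability $C\varepsilon^\beta$. When it is, it is killed at the same vertex for both fields. The sign of that vertex is determined by the side of the level line on which $w$ lies, and is opposite for the two fields. So (5.1) gives

$$M^{(1)}(w)+M^{(2)}(w)=\alpha-\alpha'+O(\varepsilon^\beta)+o(1).$$

On the other hand, the walks killed in $\Delta''$ make opposite contributions to $M^{(1)}(w)$ and $M^{(2)}(w)$. The remaining walks define weights of total mass at most $C\varepsilon^\beta$, which satisfy (2.2). These weights are determined by $w$ and by two initial pieces of the level line. Lemma 2.2, a union bound and admissibility show that they contribute $O(\varepsilon^\beta)+o(1)$.

Hence $|\alpha-\alpha'|\le C\varepsilon^\beta$ for every $\varepsilon>0$. ∎

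*Proof of Claim 5.9.* By (b), applied to a disc containing a neighborhood of $\Gamma$, it suffices to treat a zero-boundary field $\xi$. Apply the isomorphism theorem to $\xi+\kappa$. The excursions that visit a small disc around the start of $\Gamma$ have intensity $\kappa^2/2$ times the capacity of that disc, which is bounded below. After this visit they move as the random walk, so they follow $\Gamma$ with probability bounded below. The probability that none does so is at most $e^{-c\kappa^2}$. ∎

*Proof of Claim 5.10.* Choose a smooth $f$, compactly supported in $\Delta$, equal to $1$ near the circle $|z-o|=5/4$ and to $-1$ near the circle $|z-o|=7/4$. By Claim 5.9, for large $\kappa$ the field $\xi+\kappa f$ is likely to have a positive circuit near the first circle and a negative circuit near the second. There is then an interface loop between them, positive on its inner side. By the Cameron–Martin formula, $\xi$ itself has such a loop in $\{1<|z-o|<2\}$ with probability bounded below.

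Let $\ell$ be the innermost such loop, and let $\ell^-$ be the set of vertices adjacent to it on the outside. Condition on $\ell$, on the field inside it, and on $\xi|_{\ell^-}$. The field outside is then a DGFF with nonpositive boundary values. We apply the isomorphism theorem to its negative.

Let $z_0=o+5i$. Consider the walk killed on $\ell^-$ and outside $U$. Let $F_e(z)$ be the expectation, for the walk started at $z$, of $|\xi|$ at the killing point, on the event that this point is on the eastern part of $\ell^-$. Define $F_w$ in the same way with the western part.

From $z_0$, each of these two events has probability bounded below, and the hitting probabilities satisfy (2.2). Prescribing an interface loop is a conditioning covered by Lemma 2.2, and a configuration has at most $C\delta_n^{-2}$ loops. So a union bound gives $F_e(z_0),F_w(z_0)\ge c$, outside an event of vanishing probability.

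Let $B\Subset U$ be a small disc centered at $z_0$. Let $\varrho(v)$ be the weight of the paths in $U$ that start on the eastern part of $\ell^-$ and first enter $B$ at $v$, each multiplied by $|\xi|$ at its starting point. By reversibility,

$$F_e(z_0)=\sum_v\varrho(v)G(v,z_0)\le C\sum_v\varrho(v),$$

where $G$ is the Green function of the killed walk. The excursions in $U$ from the eastern part to the western part therefore have intensity at least

$$\tfrac12\sum_v\varrho(v)F_w(v)\ge c\,F_e(z_0)F_w(z_0),$$

by Harnack's inequality. So one of them occurs with probability bounded below. Erase its loops to get $\pi_-$. Join the inner neighbors of its endpoints along the inner side of $\ell$ to get $\pi_+$. ∎

*Proof of Claim 5.11.* Let $\varphi^{(1)},\varphi^{(2)}$ be the fields from (b), equal to $\xi$ and $-\xi$ on $\Delta'$. Let $p$ be the lower bound in Claim 5.10. Each event called *likely* below is arranged to fail with asymptotic probability at most $p/100$.

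*Construction of the fields.* Consider the southern segment $o+[-9i,3i]$ and the northern segment $o+[4i,9i]$. We extend them outside $\Delta$ to two polygonal paths $\Gamma^+$ and $\Gamma^-$, at distance at least $1$ from each other, such that:

- $\Gamma^+$ stays below height $35$ and contains $[-R,R]+\frac32i$;
- $\Gamma^-$ stays above height $5$ and contains $[38i,42i]$.

For $j=1$, $\Gamma^+$ extends the southern segment and $\Gamma^-$ the northern one. For $j=2$ the roles are exchanged, and the two paths go around $\Delta$ on opposite sides.

Let $f^\pm\ge0$ be smooth, equal to $1$ within distance $\frac1{10}$ of $\Gamma^\pm$, and zero beyond distance $\frac14$. Choose them so that the functions $f^+-f^-$ for $j=1$ and $j=2$ are opposite on $\Delta'$. We now fix four parameters in order.

1. SLE₄ reaches every height, and $\varphi^{(j)}$ is admissible. So we can choose $R$ such that the level line of $\varphi^{(j)}$ is likely to reach height $2$ while $|\operatorname{Re}z|<R-1$. The vertices on its left form a positive path from the tip to that height.
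2. By Claim 5.9, we can choose $\kappa$ such that $\varphi^{(j)}+\kappa(f^+-f^-)$ is likely to have a positive path along $\Gamma^+$ and a negative path along $\Gamma^-$. The positive path from step 1 is still positive, and it crosses the path along $\Gamma^+$.
3. This new field is admissible. So we can choose $R'$ such that its level line is likely to reach height $41$ while $|\operatorname{Re}z|<R'-1$. The vertices on its right form a negative path from the tip to that height.
4. Subtract a large multiple of a bump function along $[-R',R']+40i$. By Claim 5.9, this is likely to create a negative path along that segment. It joins the path from step 3 to the path along $\Gamma^-$. Nothing changes below height $39$.

The two resulting fields are admissible, and opposite on $\Delta'$.

*Comparison of the level lines.* With probability at least $p/2$, all these events and that of Claim 5.10 occur. The path along the southern segment crosses $\ell$, and the modification there does not touch $\pi_-$. The path along the northern segment crosses $\pi_-$, and the modification there does not touch $\ell$.

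So in each of the two fields, $\partial Q$ consists of a positive arc joined to $\partial^+$ by a positive path and a negative arc joined to $\partial^-$ by a negative path. By (2.1), the level line crosses an edge inside $Q$ exactly when its endpoints are joined, within $Q$, to these two arcs by paths of the corresponding signs. This condition is unchanged when all signs in $Q$ are reversed. Hence the two level lines cross the same edges in $Q$.

The paths along the two segments end near $o+3i$ and $o+4i$, on opposite sides of the level line. So the level line meets $B(o+\frac72i,\frac34)$.

Finally, $\partial Q$ and the two paths joining it to the tip lie in a deterministic bounded set. The level line crosses them only at the two edges joining $\pi_+$ to $\pi_-$. It therefore stays in a bounded set until it has left $Q$, and this bounds the capacity time $T$. ∎

### 5.4 Reformulation and proof of Theorem 1.1

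**Theorem 5.12.** *In the setting of Section 2, $\gamma$ converges in law to chordal SLE₄ in $\Omega$ from $a$ to $b$, for the uniform metric on curves modulo reparametrization. Jointly, its driving function converges to $W=2B$, with $B$ a standard Brownian motion, and the conditional mean of the field converges to*

$$M_t(z)=\frac{2\lambda}\pi\arg(g_t(z)-W_t)-\lambda.$$

*Proof.* Let $\mathbb Q$ be a subsequential limit of the trivial zoom. Under $\mathbb Q$, $\mu_0=\lambda$ on $(-\infty,0)$ and $\mu_0=-\lambda$ on $(0,\infty)$. Let $\alpha$ be the smallest constant such that $\mathbb Q$-almost surely $\mu_t\le\alpha$ for all $t$. Suppose that $\alpha>\lambda$.

*A limit that is constant on the left.* Apply Proposition 5.3 to the set of laws in $\mathcal S$ with $\mu\le\alpha$. Alternative (2), together with (S2), would give $\mu\le\max(\lambda,\alpha-\theta)$ under $\mathbb Q$, contrary to the choice of $\alpha$. So the stable set $\mathcal K_1$ of laws with $\mu_t=\alpha$ on $(-\infty,W_t)$ for all $t$ is nonempty.

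*A limit that is constant on both sides.* Let $\alpha'$ be the smallest number such that $\mu\ge-\alpha'$ under some law in $\mathcal K_1$. It exists by compactness. Let $\mathcal K_2\subset\mathcal K_1$ be the stable set of laws with this bound, and apply the mirror form of Proposition 5.3 to it.

Suppose that alternative (2) holds, so that $\mu_t\ge-\alpha'+\theta$ on $(W_t,R_t)$. Every Loewner chain has a rational time $s$ with $R_s>W_s$. Indeed, otherwise $W$ is nondecreasing by (3.1), hence differentiable at some point. Near that point we get a contradiction with the bound

$$R_s\ge\min_{[u,s]}W+\sqrt{2(s-u)},\qquad u<s,$$

which follows from integrating the Loewner equation.

Take a law in $\mathcal K_2$ and a time $s$ with $R_s>W_s$ with positive probability. Restart at $s$ on this event, and scale by $y\to0$. Any limit is a law in $\mathcal K_1$ with $\mu\ge-\alpha'+\theta$, which contradicts the choice of $\alpha'$.

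So alternative (1) holds: some law in $\mathcal S$ has the constant values $\alpha$ and $-\alpha'$ on the two sides. Proposition 5.8 gives $\alpha=\lambda$, a contradiction.

*Conclusion.* We have shown that $\mu\le\lambda$ under $\mathbb Q$. Symmetrically, $\mu\ge-\lambda$. Proposition 5.2 and Lemma 5.1 now identify $\mathbb Q$, which proves convergence of the driving function and of the conditional mean.

The reversal of $\gamma$ is the level line of $-\varphi$ from $b_\delta$ to $a_\delta$, so its driving function converges too. Sheffield and Sun [18, Corollary 1.8] proved the following for random simple curves that touch the boundary only at their endpoints: if the forward and reverse driving functions both converge in law to that of SLE$_\kappa$ with $\kappa\le4$, then the curves converge in law to SLE$_\kappa$ in the uniform metric. This applies to $\psi_\delta(\gamma)$. Uniform convergence of $\psi_\delta^{-1}$ completes the proof. ∎

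## 6 The massive Gaussian free field and massive SLE₄

For a curve in $\Omega$ from $a$ to $b$, let $h_t$ be the bounded harmonic function in the slit domain with boundary values $1/2$ on the left and $-1/2$ on the right. Let $h^m_t$ be the bounded solution of $(-\Delta+m^2)h=0$ with the same boundary values.

We use Papon's characterization [14, Proposition 5.1 and Lemma 6.1]. If $h_t^m(z)$ is a martingale up to the swallowing time of $z$, for every $z$, then the curve is massive SLE₄ with mass $m$. This determines its law uniquely.

*Proof of Theorem 1.2.* Put

$$Y=\tfrac12\sum_xm(x)^2A_x\big(\varphi(x)^2-\mathbb E\varphi(x)^2\big).$$

The massive law has density $e^{-Y}/\mathbb Ee^{-Y}$. By Lemma 2.1(1), $\operatorname{Var}Y$ is bounded. The quadratic part of $Y$ is nonnegative, so diagonalizing it gives $\mathbb Ee^{-2Y}\le e^{2\operatorname{Var}Y}$. Also $\mathbb Ee^{-Y}\ge1$. Thus the density is bounded in $L^2$.

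By Theorem 5.12, the massive level lines are therefore tight, and every subsequential limit is absolutely continuous with respect to SLE₄. Along such a subsequence, the harmonic extension $M_k$ still converges jointly to $2\lambda h_t$.

Under the massive law, the conditional mean of the field is the martingale

$$M_k^m(z)=M_k(z)-\sum_yG_k^m(z,y)\,m(y)^2A_y\,M_k(y),$$

where $G_k^m=G_k-G_k\,m^2A\,G_k^m$ satisfies $0\le G_k^m\le G_k$. By Lemma 2.1, any limit of $G^m_k$ solves the continuum resolvent equation, so it is the massive Green function $G^m_t$.

In the sum, $M_k(y)$ is bounded at distance at least $\sqrt\delta$ from $S_k$, by (2.3). The remaining vertices contribute $o(1)$. Indeed, there $G_k(z,y)\le\delta^{\beta/3}$, while $\max|\varphi|\le\log^2(1/\delta)$ with probability tending to one. Hence

$$M^m_k(z)\longrightarrow2\lambda\Big(h_t(z)-\int G_t^m(z,y)\,m(y)^2\,h_t(y)\,dy\Big)=2\lambda h_t^m(z).$$

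Stop the curve when it comes within a fixed distance of $z$. Then $M_k^m(z)$ has conditionally Gaussian increments of bounded total variance, so it is uniformly integrable. The limit $h_t^m(z)$ is thus a bounded local martingale, hence a martingale. Papon's characterization identifies every subsequential limit as massive SLE₄. ∎
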